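# Quantum cluster structures and dual canonical bases on products of principal affine spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mouquin constructed a formal deformation quantization of a product of principal affine spaces of a semisimple group. We prove that its natural form over $\mathbb Z[q^{\pm1/2}]$ is an upper quantum cluster algebra, with no frozen variable inverted. All its quantum cluster monomials belong, up to powers of $q^{1/2}$, to Lusztig's dual canonical bases of tensor products. The same holds for products of arbitrary parabolic base affine spaces, and for the quantum configuration space of any number of decorated flags. For full flags the classical limit is the Fock–Goncharov–Shen cluster structure.

## 1. Introduction

Let $G$ be a connected, simply connected complex semisimple group. Fix a maximal torus $T$ and opposite maximal unipotent subgroups $N^\pm$. Let $I$ index the simple roots, and let $w_0$ be the longest element of the Weyl group $W$. Put
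$$\mathcal A=G/N^+,\qquad \mathrm{Conf}_K=G\backslash\mathcal A^K,\qquad \Bbbk=\mathbb Z[q^{\pm1/2}].$$

### Previous results

Mouquin [M] defined a Poisson structure $\pi^{(m)}$ on a product of $m$ principal affine spaces. His main theorem says that a braided tensor product of quantum principal affine spaces is a formal deformation quantization of $\pi^{(m)}$. He asked how this Poisson geometry is related to the cluster structure of Fock and Goncharov.

The classical cluster structure on $\mathrm{Conf}_K$ is constructed in [FG] for type $A$ and by Goncharov and Shen [GS] in general. Ishibashi, Oya and Shen [IOS] identified its upper cluster algebra with the ring of functions on the locus where consecutive flags are in general position. The quantum case of $SL_2$ is treated in [JLSS]. Related results for $SL_n$ skein algebras are in [CHW].

For general $G$, the strongest quantum result I know is due to Ishibashi and Oya [IO] (September 2026). They study the algebra $\mathcal O_q(\mathrm{Conf}_K)$ of invariants in the braided tensor product, over a field. For $K=4$ they prove that, after inverting frozen variables, it equals a quantum cluster algebra and its upper counterpart. Their seeds restrict to $K=3$. For $K\ge5$ they construct seeds and prove one inclusion.

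### New results

For $J\subset I$, let $P_J^+$ be the monoid generated by the fundamental weights $\varpi_i$, $i\in J$. Let $H_J$ be the common stabilizer of the corresponding highest weight vectors, and put $\mathcal A_J=G/H_J$. Thus $\mathcal A_I=\mathcal A$. Mouquin's construction, recalled in §2, gives a $\Bbbk$-algebra
$$R(J_1,\dots,J_m)=\bigoplus_{\lambda_k\in P^+_{J_k}}\big(V(\lambda_1)\otimes\cdots\otimes V(\lambda_m)\big)^*$$
quantizing $\mathcal A_{J_1}\times\dots\times\mathcal A_{J_m}$. It has Lusztig's dual canonical basis as a $\Bbbk$-basis.

**Theorem 1.** *Let $m\geq1$ and let the subsets $J_k\subset I$ be arbitrary. Consider either*

* (a) *the algebra $R=R(J_1,\dots,J_m)$, or*
* (b) *the algebra $S$ of quantum group invariants in $R(I,J_1,\dots,J_{m-1},I)$.*

*There is a quantum seed pattern over $\Bbbk$ with the following properties.*

1. *The algebra equals the upper quantum cluster algebra with non-inverted frozen variables.*
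2. *Its localization at the frozen variables equals both the quantum cluster algebra and the upper quantum cluster algebra with inverted frozen variables.*
3. *Every quantum cluster monomial is, up to a power of $q^{1/2}$, an element of Lusztig's dual canonical basis.*

**Theorem 2.** *Suppose that all $J_k=I$. Up to rescaling cluster variables by nonzero constants, the following hold.*

1. *For $m\ge2$, the classical limit of the cluster structure on $S$ is the Fock–Goncharov–Shen structure on $\mathrm{Conf}_{m+1}$.*
2. *The classical limit for $R$ is obtained from the structure on $\mathrm{Conf}_{m+2}$ by fixing two adjacent flags in general position. All its clusters are log-canonical for $\pi^{(m)}$.*

Theorem 1(a) strengthens the main theorem of [M], and Theorem 2 answers the question above. Compared with [IO], Theorem 1(b) gives equality for every number of flags, integrally and without localization, and it adds the canonical basis statement. I do not claim that the cluster variables generate the algebra before the frozen variables are inverted.

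### Method and credit

We place $R$ between a quantum unipotent subgroup of a larger Kac–Moody algebra and its localization. We use the known theorems on these rings, stated in §4, and then remove the localization by a general lemma (§5).

Realizing canonical bases of tensor products in a framed quantum group goes back to Li [Li], and was developed by Fang–Lan [FL] and Fang–He [FH]. Enlarged Cartan matrices are also used by Bao–He [BH] and Qin [Q2]. We prove the multiplicative, symmetrizable version that we need.

Renormalizing seeds by frozen monomials follows Geiss–Leclerc–Schröer [GLS1], Fraser [Fr] and Francone [Fra]. Here the canonical basis forces the boundary valuations to be monomial in every seed, and this yields equality of algebras.

## 2. Conventions

For a free $\Bbbk$-module $M$, let $M^{cl}=M\otimes_\Bbbk\mathbb C$ be its specialization at $q^{1/2}=1$.

Suppose that bases are given. A submodule is *adapted* if it is spanned by part of the basis. A linear map is *adapted* if it kills some basis elements and sends the others, up to powers of $q^{1/2}$, to distinct basis elements. The graded transpose of an adapted map is adapted.

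### 2.1 Tensor products

We follow Lusztig [L], with $v=q$. Normalize the Killing form so that the numbers $d_i=(\alpha_i,\alpha_i)/2$ are positive integers with no common factor. In $U_q=U_q(\mathfrak g)$, the element $K_i$ acts on weight $\mu$ by $q^{(\alpha_i,\mu)}$, and
$$\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i^{(p)})=\sum_{p'+p''=p}q^{d_ip'p''}F_i^{(p')}\otimes F_i^{(p'')}K_i^{-p'}.\tag{1}$$
Let $\eta_\lambda$ and $\xi_\lambda$ be the highest and lowest canonical basis vectors of $V(\lambda)$. We use three standard facts about a finite-dimensional based module $M$ in the sense of [L, 27.1].

**(T1)** The module $M\otimes V(\mu)$ is generated by $M\otimes\eta_\mu$ under $U_q^-$, and the same holds for integral forms. Let $M'$ be a sum of finite-dimensional modules. Restriction to $M\otimes\eta_\mu$ identifies $\mathrm{Hom}_{U_q}(M\otimes V(\mu),M')$ with the linear maps $M\to M'$ that raise weights by $\mu$ and commute with all $E_i$. The analogous statement holds for $\xi_\mu\otimes M\subset V(\mu)\otimes M$ and the $F_i$. This is the tensor identity together with Frobenius reciprocity.

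**(T2)** Tensor products of based modules are based, associatively. If $b$ is a basis element of $M$, then $b\otimes\eta_\mu$ and $\xi_\mu\otimes b$ are canonical basis elements. Every highest element of the crystal of $M\otimes V(\mu)$ has the form $b\otimes\eta_\mu$ [L, 20.2, 27.3].

**(T3)** The invariant functionals on $M$ form an adapted subspace of $M^*$ [L, 27.2].

### 2.2 The algebra $R$

The space $\mathcal V_J=\bigoplus_{\lambda\in P_J^+}V(\lambda)$ has a $U_q$-linear coproduct
$$\delta(\eta_\lambda)=\sum_{\lambda'+\lambda''=\lambda}\eta_{\lambda'}\otimes\eta_{\lambda''}.$$
Applying (1) along a reduced word of $w_0$ gives the same formula for the vectors $\xi_\lambda$.

Let $\Theta$ be Lusztig's quasi-$R$-matrix, and put $\mathcal R=q^{(\mathrm{wt},\mathrm{wt})}\Theta^{-1}$. Let $M,M'$ be tensor products of simple modules whose highest weights add up to $\lambda,\mu$ respectively. Define the $U_q$-linear map
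$$\sigma=q^{-(\lambda,\mu)}\,\mathrm{flip}\circ\mathcal R:M\otimes M'\to M'\otimes M.$$
Since $\Theta$ lies in a completion of $U_q^-\otimes U_q^+$,
$$\sigma(x\otimes\eta_\mu)=q^{(\mathrm{wt}\,x-\lambda,\mu)}\eta_\mu\otimes x,\qquad \sigma(\xi_\lambda\otimes y)=q^{(w_0\lambda,\mathrm{wt}\,y)-(\lambda,\mu)}y\otimes\xi_\lambda.\tag{2}$$

Give $\mathcal V=\mathcal V_{J_1}\otimes\dots\otimes\mathcal V_{J_m}$ the braided coproduct, obtained by iterating $(1\otimes\sigma\otimes1)(\delta\otimes\delta)$. By (T1) and (2), it preserves integral forms, and $\sigma$ specializes to the flip. Let $R$ be the $\Bbbk$-span of the dual canonical basis of $\mathcal V$, with the dual product. Then $R^{cl}=\mathbb C[\prod_k\mathcal A_{J_k}]$.

To compare with [M], turn right modules into left modules by the anti-automorphism of [L, 19.1.1]. It is a coalgebra map that exchanges $\mathcal R$ and $\mathcal R_{21}$. Then $R$ becomes the braided tensor product of the algebras $\bigoplus V(\lambda)$, with their Cartan products, for the $R$-matrix $q^{-(\lambda,\mu)}\mathcal R$. This is the $R$-matrix $\tilde R$ of [M, §7.3]. So for $J_k=I$, our $R$ is a $\Bbbk$-form of Mouquin's $\mathbb C_\hbar[(N\backslash G)^m]$. We transport $\pi^{(m)}$ to $\mathcal A^m$ by this identification.

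The ring $\mathbb C[G^m]$ is a UFD with only constant units. Both properties pass to invariants of a connected group without nontrivial characters. Hence
$$R^{cl}\text{ and }(R^{cl})^{N^-}\text{ are UFDs with unit group }\mathbb C^\times.\tag{3}$$

### 2.3 Quantum cluster algebras

A quantum seed [BZ] consists of the following data:

* a quantum torus with basis $X^a$, $a\in\mathbb Z^n$, and product $X^aX^{a'}=q^{\Lambda(a,a')/2}X^{a+a'}$, where $\Lambda$ is an integral skew form;
* a division of the standard basis $e_1,\dots,e_n$ into mutable and frozen vectors;
* for each mutable $k$, a vector $b^k\in\mathbb Z^n$ with $\Lambda(b^k,e_k)>0$ and $\Lambda(b^k,e_j)=0$ for $j\ne k$.

The $b^k$ are the columns of the exchange matrix. Mutation at $k$ replaces $X^{e_k}$ by
$$X^{-e_k+[b^k]_+}+X^{-e_k+[-b^k]_+},$$
where $[\ ]_+$ is the coordinatewise positive part. The cluster monomials are the $X^a$ with $a\ge0$, in all seeds.

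Let $\mathsf A$ be the algebra generated by all cluster variables and the inverses of the frozen ones. Let $\mathsf U$ be the intersection of the tori of all seeds. Let $\overline{\mathsf U}\subset\mathsf U$ consist of the elements that involve no negative power of a frozen variable in any seed.

**Twisting** (compare [GL]). Suppose that the initial torus is graded by a lattice, with $\deg X^{b^k}=0$ for all $k$. Let $\kappa$ be an integral bilinear form on that lattice. On the graded ring of fractions, put
$$x\circ y=q^{\kappa(\deg x,\deg y)}xy.$$
Write $\kappa(a,a')$ for $\kappa(\deg X^a,\deg X^{a'})$. In each seed, the elements $q^{\kappa(a,a)/2}X^a$ form a quantum torus basis for $\circ$, with form $\Lambda+\kappa-\kappa^{T}$. Since $\deg X^{b^k}=0$, the compatibility conditions and exchange relations are unchanged. So the twists of $\mathsf A,\mathsf U,\overline{\mathsf U}$ are the corresponding algebras of a seed pattern with the same exchange matrices.

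Using $\mathcal R$ in place of $q^{-(\lambda,\mu)}\mathcal R$ is such a twist, after adjoining a root of $q$. Using the inverse braiding amounts to reversing the order of the factors. Thus Theorem 1(b) also applies, after extension of scalars, to the unnormalized braided product used in [IO].

## 3. Embedding in a Kac–Moody algebra

Put $\tilde I=I\sqcup\{(i,k):1\le k\le m,\ i\in J_k\}$. Extend the form by
$$(\alpha_{(i,k)},\alpha_{(j,l)})=2d_i\delta_{ij}\delta_{kl},\qquad(\alpha_{(i,k)},\alpha_j)=-d_i\delta_{ij}.$$
This is the Cartan datum of a symmetrizable Kac–Moody algebra $\tilde{\mathfrak g}\supset\mathfrak g$, with Weyl group $\tilde W\supset W$. The weight $-\alpha_{(i,k)}$ restricts to $\varpi_i$ on $T$.

Let $\mathbf f=U_q^-(\tilde{\mathfrak g})$, with generators $\theta_j=F_j$ and twisted coproduct $r$ [L, 1.2]. Let
$$\mathrm{pr}:\mathbf f\to\mathcal M=\mathbf f\Big/\sum_{i\in I}\mathbf f\theta_i$$
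be the projection onto the parabolic Verma module of highest weight $0$. The nonzero images of canonical basis elements form a basis of $\mathcal M$ [L, 14.3]. There is a $U_q(\tilde{\mathfrak g})$-linear coproduct on $\mathcal M$ with $1\mapsto1\otimes1$. By (1), it is induced by $r^{op}$.

For $\underline\lambda=(\lambda_1,\dots,\lambda_m)$, write $\lambda_{k,i}=\langle\alpha_i^\vee,\lambda_k\rangle$. Let $\mathcal M_{\underline\lambda}$ be the part of $\mathcal M$ of degree $\lambda_{k,i}$ in each $\theta_{(i,k)}$.

Take a dominant weight of $\tilde{\mathfrak g}$ that is zero on the coroots indexed by $I$ and large on the other simple coroots. Then $\mathcal M_{\underline\lambda}$ is identified, as a $U_q$-module with basis, with a sum of weight spaces of the corresponding integrable module. Its $T$-weights are bounded above, $W$-stable and of finite multiplicity. So $\mathcal M_{\underline\lambda}$ is a finite-dimensional based $U_q$-module.

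For $\lambda\in P_{J_k}^+$ put
$$\theta_{\lambda,k}=\prod_{i\in J_k}\theta_{(i,k)}^{(\langle\alpha_i^\vee,\lambda\rangle)}.$$
The factors commute. This operator raises $T$-weights by $\lambda$ and commutes with $E_i$ for $i\in I$. By (T1), there are unique $U_q$-linear maps $\phi_k:\mathcal V_{J_1}\otimes\dots\otimes\mathcal V_{J_k}\to\mathcal M$ with $\phi_0(1)=1$ and
$$\phi_k(z\otimes\eta_\lambda)=\theta_{\lambda,k}\,\phi_{k-1}(z).\tag{4}$$
On the summand of $\mathcal V$ indexed by $\underline\lambda$, define
$$\phi=q^{-\sum_{k,i}d_i\binom{\lambda_{k,i}}2}\,\phi_m.$$

**Proposition 3.** *The map $\phi:\mathcal V\to\mathcal M$ is an injective, adapted homomorphism of coalgebras.*

*Proof.* We show by induction that $\phi_k$ maps the canonical basis injectively into the canonical basis.

If a canonical basis element $b\in\mathbf f$ has degree zero in $\theta_j$, then $\theta_j^{(n)}b$ is again canonical. Indeed, this holds modulo $\theta_j^{n+1}\mathbf f$ by [L, 14.3–14.4], and that space is zero in the relevant degree. So (4) sends the elements $b\otimes\eta_\lambda$ to distinct canonical basis elements. By (T1), $\phi_k$ therefore preserves integral forms and commutes with the bar involutions.

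By (T2) and Nakayama's lemma, the crystal lattice of the source is generated by the $b\otimes\eta_\lambda$ under the lowering Kashiwara operators. Hence $\phi_k$ preserves crystal lattices. Modulo $q^{-1}$, it sends crystal elements to crystal elements or zero, and it commutes with the Kashiwara operators.

No crystal element goes to zero, because each can be raised to some $b\otimes\eta_\lambda$. Suppose that two crystal elements have the same image. A sequence of raising operators that makes one of them highest then also makes the other highest. The map is injective on highest elements, so the two elements coincide.

Finally, a bar-invariant integral vector of the crystal lattice that is congruent to a canonical basis element equals that element. This completes the induction.

For the coproducts, use induction again. All maps involved are $U_q$-linear, so by (T1) it suffices to compare them on $z\otimes\eta_\lambda$. Write $\delta z=\sum z'\otimes z''$ with homogeneous terms. Let $\beta(z'')$ be the sum of the highest weights of the factors of $z''$, minus $\mathrm{wt}\,z''$. By (2),
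$$\delta(z\otimes\eta_\lambda)=\sum_{\lambda'+\lambda''=\lambda}\ \sum q^{-(\lambda',\beta(z''))}(z'\otimes\eta_{\lambda'})\otimes(z''\otimes\eta_{\lambda''}).$$
On the other side, $K_{(i,k)}^{-1}$ acts on $\phi_{k-1}(z'')$ by $q^{-(\varpi_i,\beta(z''))}$. So (1) gives the same formula in $\mathcal M$, apart from the factors $q^{d_ip'p''}$. These are absorbed by the rescaling, because $\binom{p'+p''}2=\binom{p'}2+\binom{p''}2+p'p''$. ∎

## 4. Quantum unipotent cells

Let $\mathbf F$ be the $\Bbbk$-span of the dual canonical basis of $\mathbf f$, with product dual to $r^{op}$. It is a domain. The functionals that factor through $\mathcal M$ form an adapted subalgebra $\mathcal M^*$. By Proposition 3, $\phi^*:\mathcal M^*\to R$ is an adapted surjection of algebras.

Let $x\mapsto x^{rev}$ be the anti-automorphism of $\mathbf f$ fixing the $\theta_j$. It preserves the canonical basis and exchanges $r$ and $r^{op}$. We state the cited results after applying it.

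For $y\in\tilde W$ and $j\in\tilde I$, consider the integrable module of highest weight $\varpi_j$. Let $\eta^*_{y\varpi_j}$ be the coefficient of its extremal canonical basis vector of weight $y\varpi_j$. Define the quantum minor $D(y,j)\in\mathbf F$ by
$$D(y,j)(x)=\eta^*_{y\varpi_j}(x^{rev}\eta_{\varpi_j}).$$

**(F1)** [Ka, §3.2] For a word $(j_1,\dots,j_l)$, the span of the monomials $\theta_{j_l}^{a_l}\cdots\theta_{j_1}^{a_1}$ depends only on the Demazure product $y$ of the word. This span $\mathbf f_y$ is adapted, and $\mathbf f_{w_0}=U_q^-$. Restriction of functionals to $\mathbf f_y$ defines a quotient algebra $\mathbf F^y$ of $\mathbf F$.

**(F2)** [Ki], [KO, §4] The quantum unipotent subgroup $\mathbf F(y)$ is an adapted subalgebra of $\mathbf F$. The map $\mathbf F(y)\to\mathbf F^y$ is injective. In both rings the minors $D(y,j)$ $q$-commute with homogeneous elements, and multiplication by them is injective and adapted. The map becomes an isomorphism after these minors are inverted, and it identifies the localized dual canonical bases. Call the common localization $\mathsf U_y$ and its basis $\mathbf L_y$. These statements pass from $\mathbb Q(q)$ to $\Bbbk$ by taking spans of the bases.

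**(F3)** [GY, Theorem B], extending [GLS2]. The ring $\mathbf F(y)$ is a quantum cluster algebra over $\Bbbk$ with non-inverted frozen variables, and $\mathsf U_y=\mathsf A=\mathsf U$. For a reduced word $(j_1,\dots,j_l)$ of $y$, the initial variables are the $D(s_{j_1}\cdots s_{j_t},j_t)$, up to powers of $q^{1/2}$. The frozen ones correspond to the last occurrences of the letters. All exchange relations are homogeneous for the root lattice grading.

**(F4)** [Q1]; see also [KKKO] for symmetric type, and [Mc]. All quantum cluster monomials lie in $q^{\mathbb Z/2}\mathbf L_y$.

**Lemma 4.** *If $s_iy>y$ for all $i\in I$, then $\mathbf F(y)\subset\mathcal M^*$.*

*Proof.* For $i\in I$, define a skew derivation of $\mathbf F$ by $(\partial_i\varphi)(x)=\varphi(x\theta_i)$. Every prefix $y'$ of a reduced word of $y$ satisfies $s_iy'>y'$. Hence $\langle\alpha_i^\vee,y'\varpi_j\rangle\ge0$, so $y'\varpi_j+\alpha_i$ is not a weight of the module. Thus $\partial_i$ kills the initial cluster variables.

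For $\varphi\in\mathbf F(y)$, there is an initial cluster monomial $X^a$ such that $X^a\varphi$ is a polynomial in those variables. Applying $\partial_i$ gives $X^a\partial_i\varphi=0$, so $\partial_i\varphi=0$. ∎

## 5. Removing the localization

**Lemma 5.** *Let $\mathsf U$ be an upper quantum cluster algebra with a $\Bbbk$-basis $\mathbf L$. Assume that $q^{\mathbb Z/2}\mathbf L$ contains all cluster monomials and is stable under left and right multiplication by frozen Laurent monomials. Let $C\subset\mathsf U$ be an adapted subalgebra such that*

* *$C^{cl}$ is a UFD with unit group $\mathbb C^\times$, and*
* *$\mathsf U^{cl}=C^{cl}[1/f]$ for some nonzero $f\in C^{cl}$.*

*Then there is a new seed pattern, with the same $\mathsf A$ and $\mathsf U$, for which $C=\overline{\mathsf U}$. Its cluster monomials lie in $q^{\mathbb Z/2}(\mathbf L\cap C)$.*

*Its frozen variables are Laurent monomials in the old ones, and they specialize to the prime factors of $f$. Its mutable variables are the old ones times frozen Laurent monomials, and they specialize to elements of $C^{cl}$ coprime to $f$.*

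*Proof.* **Step 1: frozen variables.** The cluster monomials of one seed are distinct basis elements. So its variables remain algebraically independent in the domain $\mathsf U^{cl}$, and $\mathsf U^{cl}$ lies in their Laurent polynomial ring.

A unit of $\mathsf U^{cl}$ is therefore a scalar times a Laurent monomial in every seed. Its exponent at a mutable index $k$ must vanish, because mutation at $k$ introduces a binomial that is not a monomial. Hence $(\mathsf U^{cl})^\times/\mathbb C^\times$ is the lattice of frozen Laurent monomials.

The distinct prime factors of $f$ also form a basis of this group. After rescaling, they are thus the specializations of elements $p_t=X^{\pi_t}$, where $\pi_1,\dots,\pi_s$ is a basis of the frozen lattice.

**Step 2: valuations.** For $b\in\mathbf L$, let $\nu_t(b)$ be the order of $b^{cl}$ at the prime $p_t^{cl}$. Put
$$\nu_t\Big(\sum c_bb\Big)=\min\{\nu_t(b):c_b\ne0\}.$$
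Since $C$ is adapted, $b\in C$ if and only if $b^{cl}\in C^{cl}$. Therefore
$$C=\{z\in\mathsf U:\nu_t(z)\ge0\text{ for all }t\}.\tag{5}$$
Multiplication by $p_{t'}$ on either side raises $\nu_t$ by $\delta_{tt'}$.

Let $C_t=\{z:\nu_t(z)\ge0\}$. It is the union of the sets $pC$, and also of the sets $Cp$, where $p$ runs over Laurent monomials in the $p_{t'}$ with $t'\ne t$. So $C_t$ is a ring, and $p_tC_t=C_tp_t=\{z:\nu_t(z)\ge1\}$ is an adapted ideal.

The quotient $C_t/p_tC_t$ is free over $\Bbbk$. Its specialization is a nonzero localization of $C^{cl}/(p_t^{cl})$, hence a domain. The quotient is then itself a domain: divide any two nonzero elements by the largest possible powers of $q^{1/2}-1$, and specialize. It follows that
$$\nu_t(zz')=\nu_t(z)+\nu_t(z').$$

**Step 3: the valuations are monomial.** In any seed, and for any $z=\sum c_aX^a\in\mathsf U$,
$$\nu_t(z)=\min_{c_a\ne0}\nu_t(X^a),\qquad\text{where }\ \nu_t(X^a)=\sum_ja_j\nu_t(X^{e_j}).\tag{6}$$
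Indeed, by Step 2 we may multiply $z$ by a cluster monomial and assume that all exponents are nonnegative. The $X^a$ are then distinct basis elements, up to powers of $q^{1/2}$, and (6) is the definition of $\nu_t$.

**Step 4: new seeds.** In each seed keep the torus and the vectors $b^k$, but use the following basis of $\mathbb Z^n$:
$$\pi_t\quad(\text{frozen}),\qquad e_k'=e_k-\sum_t\nu_t(X^{e_k})\pi_t\quad(k\text{ mutable}).$$
The $e_k'$-coordinate of $a$ is $a_k$, and its $\pi_t$-coordinate is $\nu_t(X^a)$. Since $\Lambda(b^k,\pi_t)=0$, this is a quantum seed. The principal part of its exchange matrix is unchanged.

We check that this renormalization commutes with mutation at $k$. Put $a^\pm=-e_k+[\pm b^k]_+$. By (6) and $\Lambda(b^k,\pi_t)=0$, the renormalization of the mutated variable $X^{a^+}+X^{a^-}$ is
$$X^{a^+-\pi}+X^{a^--\pi},\qquad\pi=\sum_t\min\{\nu_t(X^{a^+}),\nu_t(X^{a^-})\}\,\pi_t.$$
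The mutable coordinates of the two exponents are unchanged. Their $\pi_t$-coordinates have minimum zero and differ by the $\pi_t$-coordinate of $b^k$. So the exponents are $-e_k'+[\pm b^k]_+$, with positive parts taken in the new basis. This is the new exchange relation.

It remains to compare exchange matrices. The functions $\hat y_j=(X^{b^j})^{cl}$ are not changed by renormalization. Their mutation rule involves only the principal part of the matrix [FZ, Proposition 3.9]. So mutating and renormalizing in either order gives the same cluster and the same $\hat y_j$. By algebraic independence, it gives the same matrix.

The new pattern has the same $\mathsf A$ and $\mathsf U$. By (5) and (6), its $\overline{\mathsf U}$ is $C$. Its cluster monomials lie in $q^{\mathbb Z/2}\mathbf L$ and have all $\nu_t\ge0$. Its mutable variables have all $\nu_t=0$. ∎

## 6. Proof of Theorem 1

### Case (a)

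Put $c_k=\prod_{i\in J_k}s_{(i,k)}$. Let $w$ be the Demazure product
$$w=w_0*c_1*w_0*c_2*\cdots*c_m*w_0.\tag{7}$$
By (4), (T1) and (F1), we have $\phi(\mathcal V)=\mathrm{pr}(\mathbf f_w)$.

Every $i\in I$ is a left descent of $w$. So $w=w_0u$ with additive lengths, where $u$ is the shortest element of $Ww$. Then $\mathbf f_w=\mathbf f_u\mathbf f_{w_0}$, and hence $\phi(\mathcal V)=\mathrm{pr}(\mathbf f_u)$.

Thus $\phi^{-1}\circ\mathrm{pr}:\mathbf f_u\to\mathcal V$ is an adapted surjection of coalgebras. Its transpose is an adapted embedding of algebras $R\hookrightarrow\mathbf F^u$. By Lemma 4, the restriction map of (F2) factors as
$$\mathbf F(u)\subset\mathcal M^*\twoheadrightarrow R\hookrightarrow\mathbf F^u.$$
We obtain adapted inclusions
$$\mathbf F(u)\subset R\subset\mathsf U_u.$$
In particular, $\mathsf U_u^{cl}=R^{cl}[1/f]$ with $f=\prod_jD(u,j)^{cl}$. By (3) and (F2)–(F4), Lemma 5 applies. Together with the equality $\mathsf A=\mathsf U$ in (F3), it proves all three assertions.

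### Case (b)

Number the factors of $S$ by $0,\dots,m$. Put $J_m=I$ and $R=R(J_1,\dots,J_m)$. Let $C\subset R$ be the subalgebra of functionals vanishing on $\sum_{i\in I}F_i\mathcal V$.

By complete reducibility, $\phi(F_i\mathcal V)=\phi(\mathcal V)\cap\mathrm{pr}(\theta_i\mathbf f)$. The space $\theta_i\mathbf f$ is adapted [L, 14.3], so $C$ is adapted. Moreover $C^{cl}=(R^{cl})^{N^-}$. One inclusion is clear, and in each multidegree both sides have dimension equal to the number of simple summands of the tensor product.

**Step 1: $S$ is a twist of $C$.** For $\varphi\in S$ of multidegree $(\lambda_0,\dots,\lambda_m)$, put $\mathrm{res}(\varphi)(z)=\varphi(\xi_{\lambda_0}\otimes z)$. By (T1), this gives a bijection from $S$ to $C$ over the fraction field. By (T2) and (T3) it is adapted, so it is a bijection over $\Bbbk$.

Let $\psi\in S$ have multidegree $(\mu_0,\dots,\mu_m)$. The functional $\mathrm{res}(\varphi)$ is supported in weight $-w_0\lambda_0$. Hence the second formula in (2) gives
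$$\mathrm{res}(\varphi\psi)=q^{-(\lambda_0+\dots+\lambda_m,\ \mu_0)}\,\mathrm{res}(\varphi)\,\mathrm{res}(\psi).\tag{8}$$
Write a degree in the root lattice of $\tilde{\mathfrak g}$ as $\beta+\sum\lambda_{k,i}\alpha_{(i,k)}$, with $\beta$ in the root lattice of $\mathfrak g$. Then
$$\lambda_0=-w_0(\lambda_1+\dots+\lambda_m-\beta).$$
This is linear in the degree, and $\lambda_0+\dots+\lambda_m$ lies in the root lattice of $\mathfrak g$. So the exponent in (8) is an integral bilinear form of the degrees. By §2.3, it suffices to prove the theorem for $C$ with homogeneous exchange relations.

**Step 2: an embedding of $C$.** Let $u'$ be the element of case (a) attached to $(J_1,\dots,J_{m-1})$, with $u'=1$ if $m=1$. Put $v=u'c_m$. The letters of $c_m$ are distinct and do not occur in $w_0u'$. So $s_iv>v$ for all $i\in I$.

By (4), $\mathrm{pr}(\mathbf f_v)=\phi(\mathcal V^\circ)$, where
$$\mathcal V^\circ=\bigoplus_\lambda\mathcal V_{J_1}\otimes\dots\otimes\mathcal V_{J_{m-1}}\otimes\eta_\lambda.$$
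Transposing gives an adapted algebra map $\rho:R\to\mathbf F^v\subset\mathsf U_v$, whose kernel is the annihilator of $\mathcal V^\circ$. By Lemma 4, its image contains $\mathbf F(v)$. It is injective on $C$, because $\mathcal V=U_q^-\mathcal V^\circ$. Thus $C$ is an adapted subalgebra of $\mathsf U_v$.

**Step 3: $\mathsf U_v^{cl}$ is a localization of $C^{cl}$.** The kernel of $\rho^{cl}$ is the ideal of functions vanishing on
$$Z=\{(A_1,\dots,A_m):A_m\in TN^+/N^+\}.$$
For $A_m=g_mN^+$, put $a_i=\eta^*_{\varpi_i}(g_m\eta_{\varpi_i})$. Then $a_i\in C^{cl}$. Put $a=\prod_ia_i$.

The action map identifies $N^-\times Z$ with the open set $\{a\ne0\}$. So every function in $R^{cl}$ agrees on $Z$ with an element of $C^{cl}[1/a]$.

The minor $D(v,(i,m))$ has degree $u'\alpha_{(i,m)}$. It is therefore the image of an element of $R$ with $\lambda_m=\varpi_i$. On $Z$, the specialization of such an element equals $a_i$ times a regular function of $A_1,\dots,A_{m-1}$. The minor is a unit of $\mathsf U_v^{cl}$, so $a_i$ is a unit too. We conclude that
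$$\mathbf F(v)^{cl}\subset C^{cl}[1/a]\subset\mathsf U_v^{cl}.$$
For large $n$, the element $f=a^n\prod_jD(v,j)^{cl}$ lies in $aC^{cl}$, and $\mathsf U_v^{cl}=C^{cl}[1/f]$.

By (3), Lemma 5 applies to $C\subset\mathsf U_v$. It leaves the elements $X^{b^k}$ unchanged, so they still have degree zero. Twisting by (8) finishes the proof. ∎

**Example.** Let $G=SL_2$ and $m=2$, and let $a_k,b_k$ be the coordinates on the $k$-th copy of $\mathcal A=\mathbb C^2\setminus0$. Here $u=c_1w_0c_2w_0$. The minors of (F3) specialize to
$$a_1,\qquad b_1,\qquad d=b_1a_2-a_1b_2,\qquad a_1b_2,$$
and only $b_1$ is mutable. Lemma 5 replaces the reducible frozen variable $a_1b_2$ by $b_2$. The classical exchange relation is $b_1a_2=a_1b_2+d$.

## 7. Proof of Theorem 2

In this section all $J_k=I$ and $q=1$. We write $\doteq$ for equality up to a nonzero constant.

### 7.1 The Goncharov–Shen coordinates

Let $\bar w_0\in G$ be the lift of $w_0$ with $\bar w_0\eta_\lambda=\xi_\lambda$. For flags $A=gN^+$ and $A'=g'N^+$, put
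$$\Omega_i(A,A')=\eta^*_{\varpi_i}(\bar w_0g^{-1}g'\eta_{\varpi_i}),\qquad\Omega_\gamma=\prod_{i\in I}\Omega_i^{\langle\alpha_i^\vee,\gamma\rangle}.$$
If the pair is in general position, $A'$ has a unique representative with $g^{-1}g'\in\bar w_0^{-1}N^-T$. Using this representative, define for $\gamma\in W\varpi_i$ and $A''=g''N^+$
$$\chi_\gamma(A,A',A'')=\eta_\gamma^*(g'^{-1}g''\eta_{\varpi_i}),\qquad\tau_\gamma=\Omega_{[\gamma]_+}(A,A')\,\chi_\gamma.$$
Here $[\gamma]_+$ is the positive part in the basis of fundamental weights.

The function $\tau_\gamma$ is regular, and it spans the $G$-invariant functionals on
$$V(-w_0[\gamma]_+)\otimes V([-\gamma]_+)\otimes V(\varpi_i).\tag{9}$$
Indeed, a nonzero invariant exists by [PRV], because $\gamma$ is extremal and $[-\gamma]_++\gamma=[\gamma]_+$ is dominant. By weights, its value at $(\bar w_0N^+,hN^+,A'')$, for $h\in T$, is a constant times $h^{[-\gamma]_+}\eta^*_\gamma(g''\eta_{\varpi_i})$. This agrees with $\tau_\gamma$, and the $G$-translates of such triples are dense. In particular,
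$$\tau_{\varpi_i}\doteq\Omega_i(A,A''),\qquad\tau_{w_0\varpi_i}\doteq\Omega_i(A',A'').$$

We use two known facts.

**(G1)** [GS]; see also [LL]. Choose a reduced word of $w_0$ for a triangle with distinguished vertex $A''$. Its cluster coordinates are, up to constants, the $\Omega_i(A,A')$ and the invariants $\tau_{y\varpi_i}$, where $y$ runs over the prefixes of the word. A cluster of $\mathrm{Conf}_K$ is obtained by taking the union over a triangulation of the $K$-gon. The frozen variables are the functions $\Omega_i$ of the sides, which we call *side functions*.

**(G2)** [IOS, Theorem 4.3] The upper cluster algebra of this structure is $\mathbb C[\mathcal A^K]^G$ localized at the side functions.

### 7.2 Computing the minors

The size of a cluster in case (a) is $\ell(u)$. It also equals $\dim\mathcal A^m=m(\ell(w_0)+|I|)$. So the length of $w$ equals the number of letters in (7), and that word is reduced. Hence
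$$u=c_1w_0\cdots c_mw_0,\qquad v=c_1w_0\cdots w_0c_m,$$
and we may use any reduced word for each copy of $w_0$.

Every initial minor has the form $D(y,j)$ with $y=c_1w_0\cdots w_0c_ky'$. Here either $j\in I$ and $y'$ is a prefix of the $k$-th word for $w_0$, or $j=(i,k)$ and $y'=1$. For $l\le k$ put
$$\gamma_l=c_lw_0\cdots w_0c_ky'\varpi_j.$$

**Lemma 6.** *Put $A_0=\bar w_0N^+$. Where consecutive flags among $A_0,\dots,A_m$ are in general position,*
$$D(y,j)\doteq\prod_{l=1}^k\Omega_{\gamma_l}(A_{l-1},A_l)\cdot\begin{cases}\chi_{y'\varpi_j}(A_{k-1},A_k,N^+),&j\in I,\\ 1,&j\notin I.\end{cases}$$

*Proof.* Put $g_0=\bar w_0$. Choose representatives $g_l$ of $A_l$ with $g_{l-1}^{-1}g_l=\bar w_0^{-1}n_lh_l$, where $n_l\in N^-$ and $h_l\in T$. Then $h_l^\gamma=\Omega_\gamma(A_{l-1},A_l)$ and $g_1=n_1h_1$.

By (4) and equivariance,
$$\phi(g_1\eta_{\lambda_1}\otimes\dots\otimes g_m\eta_{\lambda_m})=\mathrm{pr}\big(\mathrm{Ad}_{g_m}(\theta_{\lambda_m,m})\cdots\mathrm{Ad}_{g_1}(\theta_{\lambda_1,1})\big).$$
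On each homogeneous component, $rev$ agrees up to sign with the antipode, which commutes with $\mathrm{Ad}$. Put $x_l=\exp(\sum_i\theta_{(i,l)})$. Then
$$D(y,j)\doteq\eta^*_{\gamma_1}\big(g_1x_1g_1^{-1}\cdots g_mx_mg_m^{-1}\eta_{\varpi_j}\big).$$
Define $z_l'=g_l^{-1}\prod_{p>l}(g_px_pg_p^{-1})\,\eta_{\varpi_j}$, with factors in increasing order, and put $z_l=x_lz_l'$. The last expression is then $\eta^*_{\gamma_1}(n_1h_1z_1)$. We make three observations.

1. Since (7) is reduced, $\langle\alpha_i^\vee,\gamma_l\rangle\ge0$ for $i\in I$. So $\eta^*_{\gamma_l}$ is $N^-$-invariant, and $\eta^*_{\gamma_l}(n_lh_lz_l)=h_l^{\gamma_l}\eta^*_{\gamma_l}(z_l)$.
2. The weights of $z_l'$ differ from $\varpi_j$ by sums of simple roots other than the $\alpha_{(i,l)}$. The only such weight from which $x_l$ can reach $\gamma_l$ is $c_l\gamma_l$. So $\eta^*_{\gamma_l}(z_l)\doteq\eta^*_{c_l\gamma_l}(z_l')$.
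3. For $l<k$ we have $c_l\gamma_l=w_0\gamma_{l+1}$ and $z_l'=\bar w_0^{-1}n_{l+1}h_{l+1}z_{l+1}$. So $\eta^*_{c_l\gamma_l}(z'_l)\doteq\eta^*_{\gamma_{l+1}}(n_{l+1}h_{l+1}z_{l+1})$.

Iterating gives $D(y,j)\doteq\prod_{l\le k}h_l^{\gamma_l}\cdot\eta^*_{y'\varpi_j}(z_k')$. By weights, the $x_p$ with $p>k$ can be dropped from the last factor. What remains is $\eta^*_{y'\varpi_j}(g_k^{-1}\eta_{\varpi_j})$, which is the stated function. ∎

### 7.3 The initial clusters

Consider $S$ with $m\ge2$. The map $\mathrm{res}$ specializes to setting $A_0=\bar w_0N^+$. On $Z$, for $\gamma\in W\varpi_i$ and $k<m$,
$$\chi_\gamma(A_{k-1},A_k,N^+)=\chi_\gamma(A_{k-1},A_k,A_m)\big/\Omega_i(A_0,A_m).$$
So by Lemma 6, every frozen minor is a Laurent monomial in the side functions of the polygon $(A_0,\dots,A_m)$. Every mutable minor is such a monomial times some $\tau_\gamma(A_{k-1},A_k,A_m)$.

The side functions are irreducible in $S^{cl}$, because a proper factor would be a nonconstant invariant of a single flag. So each new frozen variable from Lemma 5 is a side function, up to a constant. Both sets have $(m+1)|I|$ elements, so they coincide.

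Next, a function $\tau_\gamma$ that comes from a mutable minor is divisible by no side function. By (9), there are only two possibilities to exclude.

* Division by $\Omega_j(A_{k-1},A_k)$ is impossible, because $[\gamma]_+$ and $[-\gamma]_+$ have disjoint supports.
* Division by a side function involving $A_m$ would leave a homogeneous invariant of $(A_{k-1},A_k)$. Such an invariant is a constant times a monomial in side functions. The mutable variable would then be a unit, contrary to Step 1 of Lemma 5.

Hence the new mutable variables are the $\tau_\gamma$ themselves, up to constants. By (G1), our initial cluster is the Goncharov–Shen cluster of the fan triangulation with apex $A_m$.

For $R$, put $A_{m+1}=N^+$. The locus in $\mathrm{Conf}_{m+2}$ where the first and last flags are in general position is $\mathcal A^m\times T$, parametrized by $(\bar w_0N^+,A_1,\dots,A_m,hN^+)$. A multihomogeneous function there is a character of $T$ times its restriction to $h=1$.

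Thus the irreducibility and non-divisibility statements above pass to $\mathcal A^m$, for the $(m+1)|I|$ functions of the remaining sides. Lemma 6 and the same count now show that the initial cluster of $R$ is the restriction of the fan cluster with apex $A_{m+1}$.

### 7.4 Exchange relations and the Poisson bracket

We have two seeds with the same cluster, up to constants, in the same localized function ring $\mathcal O$. For each seed, $\mathcal O$ contains the adjacent cluster variables and lies in the adjacent Laurent rings. For our seed this is Step 1 of Lemma 5. For the other seed it is (G2), followed by restriction to $h=1$ in the case of $R$.

Let $x$ be the $k$-th mutable variable, and let $P,P'$ be its exchange binomials in the two seeds. Then $P'/x=(P'/P)(P/x)$ is a Laurent polynomial in the adjacent cluster containing $P/x$. So $P$ divides $P'$ in the Laurent ring of the variables other than $x$. By symmetry, $P$ and $P'$ are associates. Therefore $\hat y_k'=\hat y_k^{\pm1}$.

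By skew-symmetrizability, the sign is constant on each connected component of the principal part of the exchange matrix. Negating all columns of one component changes no cluster variable. So we may assume $\hat y_k'=\hat y_k$ for all $k$. The separation formula [FZ, Corollary 6.3] then shows that all corresponding cluster variables agree up to constants.

Finally, the variables of any quantum cluster of $R$ commute up to powers of $q$. By §2.2 and Mouquin's theorem, the semiclassical bracket of $R$ is a nonzero constant multiple of $\pi^{(m)}$. So every classical cluster is log-canonical for $\pi^{(m)}$. ∎
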